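# A PENROSE TYPE INEQUALITY FOR MEAN CONVEX DOMAINS

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove Gromov's conjecture that a domain of $\mathbb R^n$ with mean curvature at least $n-1$, which contains a ball of radius $1-\varepsilon$, can be cut near this ball along a hypersurface of small area. The area is $O(\varepsilon^{(n-1)/(n-2)})$. This order is optimal, and so is our estimate for the distance of the cut from the ball. We obtain versions under lower Ricci curvature bounds. The same method gives the optimal form of the Abresch–Gromoll excess inequality.

# Contents

1. Introduction
2. The measure $-\Delta d$ and a weighted inequality
3. Proof of Theorem B
4. Proof of Theorem A
5. From mean convex boundaries to the Abresch–Gromoll inequality

# 1 Introduction

The inradius inequality for an open set $\Omega\subsetneq\mathbb R^n$ with smooth boundary states that

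$$H\ge n-1\ \text{ on }\partial\Omega\quad\Longrightarrow\quad d\le 1\ \text{ in }\Omega. \tag{1.1}$$

Here $d(x):=\operatorname{dist}(x,\partial\Omega)$ and $H$ is the sum of the principal curvatures, so that $H=n-1$ for the unit ball. If $\Omega$ is connected and $d=1$ at some point, then $\Omega$ is a unit ball. Both facts extend to manifolds with a lower Ricci curvature bound; see [Ka], [Li] and [Sa].

This rigidity is not stable in the Hausdorff sense: a Delaunay unduloid bounds an infinite chain of almost unit balls joined by thin necks. Motivated by the Penrose inequality, Gromov conjectured that an almost extremal ball is always joined to the rest of the domain through necks of small total area.

**Conjecture** ([Gr2], Conjecture 5) *Let $X_i\subsetneq\mathbb R^n$ be smooth closed domains containing the closed unit ball $B$, with $H_{\partial X_i}\ge h_i\to n-1$. Then there are compact domains $B_i'$ with smooth boundaries such that $\bigcap_iB_i'=B$ and $\mathcal H^{n-1}(\partial B_i'\cap X_i)\to0$.*

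Gromov shows in [Gr2]-§3 that the necks have small inradius, and that they can be closed by a continuous map of small displacement. This gives no bound for their area, because their number is not controlled. We know of no later progress on the conjecture.

For $n=2$ there are no necks. By Blaschke's rolling theorem, each component of a plane set with $H\ge1$ is convex and lies in a unit disc, so a nearby outer parallel curve does the job. We assume $n\ge3$ from now on, write $B_R$ for the open ball of radius $R$ about the origin, and set

$$\delta(\varepsilon):=\begin{cases}\varepsilon\log(1/\varepsilon), & n=3,\\ \varepsilon^{1/(n-2)}, & n\ge4.\end{cases}$$

**Theorem A** *There are $\varepsilon_0,C>0$, depending only on $n$, with the following property. Let $\Omega\subsetneq\mathbb R^n$ be open, with smooth boundary and $H\ge n-1$. Suppose that $B_{1-\varepsilon}\subset\Omega$, where $0<\varepsilon\le\varepsilon_0$. Then there is a smooth, compact, star-shaped domain $B'$ such that*

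$$B_{1-\varepsilon}\subset B'\subset B_{1+C\delta(\varepsilon)},\qquad \mathcal H^{n-1}(\partial B'\cap\overline\Omega)\le C\varepsilon^{\frac{n-1}{n-2}}. \tag{1.2}$$

*The statement becomes false if either $C\delta(\varepsilon)$ or $C\varepsilon^{(n-1)/(n-2)}$ is replaced by a quantity of smaller order.*

The set $\Omega$ may be unbounded or disconnected. In the situation of the Conjecture, choose $\varepsilon_i\downarrow0$ with $(n-1)(1-\varepsilon_i)\le h_i$ and apply Theorem A to the interior of $(1-\varepsilon_i)X_i$. This yields

**Corollary** *Gromov's conjecture holds in every dimension.*

If $A$ denotes the area of the cut, then (1.2) reads $\varepsilon\ge cA^{(n-2)/(n-1)}$. This has the form of the Riemannian Penrose inequality ([HI], [BL]), with the inradius deficit in place of the mass. We do not determine the best constant $c$.

Three related results should be mentioned. In [DS], stability of the positive mass theorem is proved after cutting along a surface of small area. A Penrose inequality for asymptotically flat mean convex surfaces in $\mathbb R^3$ is proved in [EK]. Sharp stability estimates under the opposite hypothesis $H\le n-1$, with a perimeter deficit, are obtained in [KM].

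The phenomenon is not special to $\mathbb R^n$. Fix $\kappa<\pi^2$, let $\sigma$ solve $\sigma''+\kappa\sigma=0$, $\sigma(0)=0$, $\sigma'(0)=1$, and put $k:=(n-1)\sigma'/\sigma$. Let $M$ be a smooth, connected, metrically complete Riemannian $n$-manifold with nonempty boundary and interior $\Omega$, such that

$$\operatorname{Ric}\ge(n-1)\kappa\ \text{ in }M,\qquad H\ge k(1)\ \text{ on }\partial M. \tag{H}$$

Then again $d\le1$. We denote volume by $|\cdot|$ and perimeter relative to $\Omega$ by $P(\cdot\,;\Omega)$.

**Theorem B** *There are $\varepsilon_0,C,\gamma>0$, depending only on $n$ and $\kappa$, with the following property. Let $M$ satisfy* (H)*, and let $p\in M$ have $r:=d(p)\ge1-\varepsilon$, where $0<\varepsilon\le\varepsilon_0$.*

*(i) If $M$ is a domain in a complete manifold without boundary having $\operatorname{Ric}\ge(n-1)\kappa$, then there is an open set $W\subset\Omega$ such that*

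$$B(p,r)\subset W\subset B(p,r+C\delta(\varepsilon)),\qquad P(W;\Omega)\le C\varepsilon\,\delta(\varepsilon)\,|B(p,r)|. \tag{1.3}$$

*(ii) In general, (1.3) holds with $\varepsilon^\gamma$ in place of $\delta(\varepsilon)$.*

No lower volume bound is assumed. For $n\ge4$ the orders in (1.3) are the optimal ones of (1.2). For $n=3$ the area bound is weaker than (1.2) by a logarithm, and we do not know whether this loss is necessary.

The proof of Theorem B rests on an estimate for an excess function, and this estimate has a counterpart without boundary. Let $p_1,p_2$ be the endpoints of a minimizing geodesic in a complete manifold with $\operatorname{Ric}\ge0$. For a point $x$, let $h$ be its distance from this geodesic, and set

$$\ell:=\min_i\operatorname{dist}(x,p_i),\qquad v(x):=\operatorname{dist}(x,p_1)+\operatorname{dist}(x,p_2)-\operatorname{dist}(p_1,p_2).$$

The inequality of Abresch and Gromoll [AG] is

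$$v(x)\le 8h\,(h/\ell)^{1/(n-1)},\qquad h\le\ell/2. \tag{1.4}$$

Colding and Naber [CN] obtained a stronger bound for averages of $v$. To our knowledge the exponent in the pointwise bound has not been improved.

**Theorem C** *In a complete $n$-manifold without boundary with $\operatorname{Ric}\ge0$, $n\ge3$, we have*

$$v(x)\le C(n)\,h\,\delta(h/\ell),\qquad 0<h\le\ell/2. \tag{1.5}$$

*For every $n\ge3$ there is a complete metric of positive Ricci curvature on $\mathbb R^n$ for which $\delta$ cannot be replaced by a function of smaller order at $0$.*

Thus, for $n\ge4$, the correct exponent in (1.4) is $1/(n-2)$.

Our starting point is the method used by Psaradakis [Ps] for $L^1$ Hardy inequalities. There, semiconcavity shows that $-\Delta d$ is a measure with nonnegative singular part. Its absolutely continuous part is bounded below by the mean curvature (see also [Gr1], [LLL]). The measure is then integrated against weights depending on $d$, using $|\nabla d|=1$.

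Here we keep the remainder in this lower bound, since it measures the normal segments that end early. We let the weights depend also on the distance $\rho$ from the center of the ball. The identities $|\nabla d|=|\nabla\rho|=1$ give

$$\nabla(\rho+d)\cdot\nabla(\rho-d)=0.$$

Hence an inequality for $\Delta(\rho+d)$ can be restricted to a thin layer in the variable $\rho-d$ with no cutoff error. This gains one dimension and produces the exponent $1/(n-2)$.

In §2 we establish the weighted inequality on layers. From it we deduce in §3 a uniform estimate for the excess, and then Theorem B. Theorem A is proved in §4 and Theorem C in §5. Each of these two sections ends with the example showing optimality.

# 2 The measure $-\Delta d$ and a weighted inequality

In §2 and §3 we work under the assumptions of Theorem B, with $\varepsilon\le1/8$, and put $V:=|B(p,r)|$. The letters $c,C$ denote positive constants depending only on $n$ and $\kappa$. Note that $k'=-(n-1)\sigma^{-2}$, so

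$$c\le-k'(t)\le Ct^{-2},\qquad 0<t\le1. \tag{2.1}$$

We use the following standard consequence of semiconcavity [MM] and Laplacian comparison.

**(S)** Let $f$ be the distance from a compact set $Z\subset\Omega$. Let $O\subset\Omega\setminus Z$ be an open set such that shortest paths from points of $O$ to $Z$ avoid $\partial M$. Then $f$ has a second order expansion at almost every point of $O$, and $\Delta f$ is a Radon measure on $O$ with nonpositive singular part. Its density $\Delta_{ac}f$ is the pointwise Laplacian, and $\Delta_{ac}f\le k(\min\{f,1\})$.

## 2.1 The remainder in the lower bound for $-\Delta d$

For $y\in\partial M$, let $\gamma_y$ be the inward normal geodesic and let $l(y):=\sup\{t:d(\gamma_y(t))=t\}\in(0,1]$. The map $(y,t)\mapsto\gamma_y(t)$ is a diffeomorphism from $\{0<t<l(y)\}$ onto an open subset of $\Omega$ of full measure. If $J(y,t)$ is its Jacobian, then $\Delta d=\partial_tJ/J$ on this set. By the Heintze–Karcher comparison,

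$$j(y,t):=J(y,t)\,\sigma(1-t)^{1-n}$$

is nonincreasing in $t$. For these facts see [HK] and [Sa].

The next Lemma is an explicit form of [Ps]-Theorem B. Formulas of this kind hold in great generality; see [CM].

**Lemma 2.1.** *In the sense of distributions in $\Omega$ we have $-\Delta d=k(1-d)+\mu$, where $\mu$ is the nonnegative Radon measure given by*

$$\int\varphi\,\mathrm d\mu=\int_{\partial M}\Big[\varphi(\gamma_y(l(y)))\,J(y,l(y))+\int_0^{l(y)}\varphi(\gamma_y(t))\,\sigma(1-t)^{n-1}|\partial_tj|\,\mathrm dt\Big]\mathrm dS_y. \tag{2.2}$$

*Proof.* For a Lipschitz function $\varphi$ with compact support in $\Omega$,

$$\int_\Omega\nabla\varphi\cdot\nabla d=\int_{\partial M}\int_0^{l(y)}(\varphi\circ\gamma_y)'\,J\,\mathrm dt\,\mathrm dS_y.$$

Integrate by parts in $t$ and use $-\partial_tJ=k(1-t)J+\sigma(1-t)^{n-1}|\partial_tj|$. The function $k(1-t)J$ is bounded, and only a relatively compact set of points $y$ contributes, so all terms are finite. ∎

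**Lemma 2.2.** *Let $0<s\le1/2$ and let $E,E'\subset\Omega$ be Borel sets. Suppose that whenever $\gamma_y(t)\in E$ with $t<l(y)$, we have $l(y)\le s$ and $\gamma_y([t,l(y)])\subset E'$. Then $|E|\le Cs\,\mu(E')$.*

*Proof.* Take $\varphi=\mathbf 1_{E'}$ in (2.2). If $\gamma_y(t)\in E$ and $t<l(y)$, the bracket is at least

$$\Big(\min_{[1/2,1]}\sigma\Big)^{n-1}j(y,t)\ge cJ(y,t).$$

Integrate this inequality over all such $t$, which lie in $(0,s)$, and then over $y$. ∎

## 2.2 The excess function

We define

$$\rho:=\operatorname{dist}(p,\cdot),\qquad v:=\rho+d-r\ge0,\qquad \tau:=\rho-d,$$

and the sets

$$U:=\{\tau<r\},\qquad U_t:=\{r-t<\tau<r\}.$$

A path from $p$ to $x$ that meets $\partial M$ has length at least $r+d(x)$. Hence shortest paths from $p$ to points of $U$ avoid $\partial M$. Bishop's comparison along these paths gives

$$|U\cap\{a<\rho<b\}|\le C(b-a)V,\qquad \tfrac14\le a<b\le1. \tag{2.3}$$

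**Lemma 2.3.** *For $\varepsilon\le t\le5/4$ and all $\alpha<\beta$,*

$$\mu(U_t)+\int_{U_t\cap\{\rho<1\}}v+\frac1{\beta-\alpha}\int_{U_t\cap\{\alpha<v<\beta\}}|\nabla v|^2\le C\varepsilon tV. \tag{2.4}$$

*Proof.* By (S) and Lemma 2.1,

$$-\Delta v\ge\mu+k(1-d)-k(\min\{\rho,1\})\quad\text{in }U\setminus\{p\}.$$

The difference of the two values of $k$ is nonnegative where $\rho\ge1$. Where $\rho<1$, we use (2.1) and $\rho-(1-d)\ge v-\varepsilon$:

- if $\rho\ge1-d$, the difference is at least $c(v-\varepsilon)$;
- if $\rho<1-d$, then $v<\varepsilon$ and the difference is at least $-C\varepsilon\rho^{-2}$.

In $U_t$ we have $\rho=(\tau+v+r)/2>r-t/2\ge1/4$. Therefore

$$-\Delta v\ge\mu+(cv-C\varepsilon)\mathbf 1_{\{\rho<1\}}\quad\text{in }U_t. \tag{2.5}$$

Moreover, $|U_t\cap\{\rho<1\}|\le CtV$ by (2.3).

We test (2.5) with $\varphi=\chi(\tau)\psi(v)$. Here $0\le\chi,\psi\le1$ are Lipschitz, $\chi$ has compact support in $(r-t,r)$, and $\psi$ is nonincreasing. Since $d\le1$, the function $\varphi$ has compact support in $U_t$. Since $\nabla\tau\cdot\nabla v=0$ a.e., the term containing $\chi'$ vanishes, and we obtain

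$$\int\varphi\,\mathrm d\mu+c\int_{\{\rho<1\}}\varphi v+\int\chi(\tau)|\psi'(v)||\nabla v|^2\le C\varepsilon tV.$$

Let $\chi$ increase to the indicator of $(r-t,r)$. The choice $\psi=1$ bounds the first two terms of (2.4). For the third, let $\psi$ decrease linearly from $1$ to $0$ on $[\alpha,\beta]$. ∎

## 2.3 Comparison of medians

If $R\le1$ and the closure of $B(x,2R)$ avoids the boundary, then

$$\inf_{a\in\mathbb R}\int_{B(x,R)}|f-a|^2\le CR^2\int_{B(x,2R)}|\nabla f|^2. \tag{2.6}$$

See [SC]-§5.6. The proof uses only minimizing geodesics between points of $B(x,R)$, and these stay in $B(x,2R)$. We combine (2.6) with a truncation familiar from equations with measure data [BG].

**Lemma 2.4.** *Let $B(x,R)$ be as above, and let $E_1,E_2$ be subsets of it, each of volume at least $c|B(x,R)|$. Let $f$ be Lipschitz and suppose that*

$$\int_{B(x,2R)\cap\{\alpha<f<\beta\}}|\nabla f|^2\le\Lambda(\beta-\alpha)\quad\text{for all }\alpha<\beta.$$

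*If $m_i$ is a median of $f$ on $E_i$, then $|m_1-m_2|\le CR^2\Lambda/|B(x,R)|$.*

*Proof.* Assume $m_1<m_2$. The truncation of $f$ to $[m_1,m_2]$ equals $m_i$ on at least half of $E_i$. Applying (2.6) to it, we get $c(m_2-m_1)^2|B(x,R)|\le CR^2\Lambda(m_2-m_1)$. ∎

# 3 Proof of Theorem B

The two cases of the Theorem differ only in the exponent $N$ of the volume estimate

$$|B(x,t/8)|\ge ct^NV\qquad\text{whenever }t>0,\ \rho(x)\le r-t. \tag{3.1}$$

In case (i), it holds with $N=n$, by the Bishop–Gromov inequality in the ambient manifold.

In case (ii), it holds with some $N=N(n,\kappa)>3$. To see this, replace $(x,t)$ by $(x',t')$, where $t'=9t/8$ and $x'$ is obtained by moving $x$ a distance $\min\{t/8,\rho(x)\}$ towards $p$. We have $B(x',t'/8)\subset B(x,t)\subset\Omega$, so $|B(x',t'/8)|\le C|B(x,t/8)|$. The condition $\rho(x)\le r-t$ persists as long as $t\le r$. After at most $C\log(2/t)$ steps we reach a pair with $8r/9\le t\le r$. For this pair $B(x,t)\supset B(p,r/2)$, and hence $|B(x,t/8)|\ge cV$.

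In this section we write $\delta:=\varepsilon^{1/(N-2)}$ if $N>3$, and $\delta:=\varepsilon\log(1/\varepsilon)$ if $N=3$.

## 3.1 A uniform estimate for the excess

**Proposition 3.1.** *There are $K\ge1$ and $\varepsilon_0>0$, depending only on $n$ and $\kappa$, such that for $\varepsilon\le\varepsilon_0$ the number $s:=K\delta$ satisfies $\varepsilon\le s\le1/100$, and*

$$v<s/4\quad\text{on }\{r-s\le\rho\le r\}.$$

*Proof.* We choose $K$ below, and then $\varepsilon_0$ so that $s\le1/100$. Suppose that $r-s\le\rho(x)\le r$ and $v(x)\ge s/4$.

Set $t_i:=(9/8)^is/32$ for $0\le i\le I$, where $I$ is the first index with $t_I\ge1/100$. Let $x_i$ be the point at distance $t_i$ from $x$ on a shortest path to $p$. Put $E_i:=B(x_i,t_i/8)$, and let $m_i$ be a median of $f:=\min\{v,s/8\}$ on $E_i$.

Since $v$ is $2$-Lipschitz, $v\ge s/8$ on $E_0$, and so $m_0=s/8$. On $E_I$ we have $r-1/4<\rho<r$. As $d\le1$, this gives $E_I\subset U_{5/4}\cap\{\rho<1\}$. Thus $m_I\le C\varepsilon$, by (2.4) and (3.1).

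Both $E_i$ and $E_{i+1}$ lie in $B(x_i,t_i/3)$, and by Bishop–Gromov each fills a definite fraction of this ball. On $B(x_i,2t_i/3)$ we have $r-34t_i<\rho<r$. At the points of this ball where $v<s/8\le4t_i$, it follows that

$$r>\tau=2\rho-v-r>r-72t_i.$$

At the other points $\nabla f=0$ a.e. Since $\varepsilon\le72t_i\le5/4$, Lemma 2.3 shows that Lemma 2.4 applies with $\Lambda=C\varepsilon t_iV$. Together with (3.1) it gives $|m_i-m_{i+1}|\le C\varepsilon t_i^{3-N}$. Summing over $i$,

$$s\le C\varepsilon s^{3-N}\ \text{ if }N>3,\qquad s\le C\varepsilon\log(1/s)\ \text{ if }N=3.$$

Since $s\ge\delta\ge\varepsilon$, in both cases $s\le C\delta$, with $C$ independent of $K$. This is a contradiction if $K>C$. ∎

## 3.2 The area of the cut

With $s$ as in Proposition 3.1, we define

$$Z:=\{\rho\le r,\ d\ge s\},\qquad d_Z:=\operatorname{dist}(\cdot,Z),\qquad W:=\{d_Z<s\}\subset\Omega.$$

By the Proposition, $\{\rho\le r-s\}\subset Z\subset B(p,r-3s/4)$. Hence

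$$B(p,r)\subset W\subset B(p,r+s/4).$$

It remains to prove that $P(W;\Omega)\le C\varepsilon sV$.

The function $g:=d+d_Z-s$ is nonnegative. We split $W\setminus Z$ into the set $G$ where $g=0$ and the set $F$ where $g>0$. A point belongs to $G$ exactly when it is an interior point of a path of length $s$ from $\partial M$ to $Z$. Such a path is a minimizing normal geodesic. So, with $\Gamma:=\{y\in\partial M:d_Z(y)=s\}$,

$$G=\{\gamma_y(t):y\in\Gamma,\ 0<t<s\},\qquad l\ge s\ \text{ on }\Gamma. \tag{3.2}$$

**Lemma 3.2.** *The set $E:=F\cap\{d_Z<s/4\}$ satisfies $|E|\le C\varepsilon s^2V$.*

*Proof.* Let $x=\gamma_y(t)\in E$, with $t<l(y)$. Then $\rho(x)<r-s/2$ and $t=d(x)>3s/4$. Also $t<s$, because $x\notin Z$.

If $l(y)\ge s$, the point $\gamma_y(s)$ would have $d=s$ and $\rho<r$, so it would belong to $Z$. This would give $d_Z(x)\le s-t$, that is, $x\in G$. Hence $l(y)<s$.

On $\gamma_y([t,l(y)])$ we therefore have $d<s$ and $r-s<\rho<r$. This segment lies in $U_{2s}$. Lemmas 2.2 and 2.3 now give $|E|\le Cs\,\mu(U_{2s})\le C\varepsilon s^2V$. ∎

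**Lemma 3.3.** *Let $a(t):=\mathcal H^{n-1}(F\cap\{d_Z=t\})$. Then $a/\sigma^{n-1}$ agrees almost everywhere on $(0,s)$ with a nonincreasing function.*

*Proof.* Let $0\le\zeta\in C_c^\infty(0,s)$. By (S),

$$-\int_{F\cup G}\zeta'(d_Z)\le\int_{F\cup G}\zeta(d_Z)\,\Delta_{ac}d_Z. \tag{3.3}$$

By (3.2), $d$ is smooth near each point of $G$. At a density point of $G$ where $d_Z$ has a second order expansion, the Hessian of $g$ vanishes, since $g=0$ on $G$. Thus $\Delta_{ac}d_Z=-\partial_tJ/J$ a.e. on $G$. Integrating by parts along the normals,

$$-\int_G\zeta'(d_Z)=-\int_\Gamma\int_0^s\zeta(s-t)\,\partial_tJ\,\mathrm dt\,\mathrm dS=\int_G\zeta(d_Z)\,\Delta_{ac}d_Z.$$

We subtract this from (3.3), and use $\Delta_{ac}d_Z\le k(d_Z)$ and the co-area formula. The result is $-\int\zeta'a\le\int\zeta ka$. In other words, $a'\le ka$ in the sense of distributions. ∎

The two Lemmas give

$$a(t)\le C|E|/s\le C\varepsilon sV\quad\text{for a.e. }t\in(s/2,s).$$

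Fix $\eta>0$. If $s-\eta<t<s$, then $\{d_Z=t\}\cap\{d>\eta\}\subset F$. So, for almost every such $t$, the perimeter of $\{d_Z<t\}$ in $\{d>\eta\}$ is at most $a(t)$. Let $t\uparrow s$, use the lower semicontinuity of perimeter, and then let $\eta\downarrow0$. We obtain $P(W;\Omega)\le C\varepsilon sV$. This proves Theorem B, with $\gamma=1/(N-2)$ in case (ii). ∎

# 4 Proof of Theorem A

In $\mathbb R^n$ we can touch the boundary with cones instead of balls. This removes the logarithm from the area bound when $n=3$, and it gives a star-shaped cut in all dimensions. The use of envelopes for mean curvature inequalities goes back at least to [CC].

## 4.1 Construction of the cut

Let $r:=d(0)\in[1-\varepsilon,1]$. Let $\vartheta$ be the distance on the unit sphere $\mathbb S$, and write $\hat y:=y/|y|$. Fix $L\in(0,1]$, to be chosen depending only on $n$. For $\eta\ge0$ and $\xi\in\mathbb S$ we set

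$$u_\eta(\xi):=\min_{y\notin\Omega}\Big\{\log|y|+L\sqrt{\vartheta(\xi,\hat y)^2+\eta^2}\Big\}. \tag{4.1}$$

These functions are $L$-Lipschitz. For $\eta>0$ they are semiconcave, being minima of uniformly semiconcave functions.

Apply Proposition 3.1, with $N=n$, to the closure of the component of $\Omega$ containing $0$. It shows that every point $r\xi$ lies within $C\delta(\varepsilon)$ of $\mathbb R^n\setminus\Omega$. Hence

$$\log r\le u_0\le\log r+C\delta(\varepsilon). \tag{4.2}$$

**Lemma 4.1.** *Let $\eta>0$, $u:=u_\eta$ and $\omega:=\sqrt{1+|\nabla u|^2}$. Then*

$$\operatorname{div}(\nabla u/\omega)\le(n-1)\varepsilon\quad\text{on }\mathbb S,\text{ in the sense of distributions.}$$

*Proof.* Let $u$ have a second order expansion at $\xi$. Let $y$ be a minimizer in (4.1), and put $b:=u(\xi)-\log|y|$. Choose a rotation $Q$ with $Q\xi=\hat y$ that moves no point of $\mathbb S$ by more than $\vartheta(\xi,\hat y)$. For every $z\notin\Omega$, (4.1) gives $u(Q^{-1}\hat z)\le\log|z|+b$. Therefore the set

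$$\{x\ne0:\ \log|x|<u(Q^{-1}\hat x)-b\}$$

is contained in $\Omega$, and it touches $\partial\Omega$ at $y$. Its mean curvature at $y$ is thus at least $H(y)\ge n-1$. By the formula for the mean curvature of a radial graph, this means that

$$\frac{n-1}{\omega}-\operatorname{div}\frac{\nabla u}{\omega}\ge(n-1)|y|\ge(n-1)(1-\varepsilon)\quad\text{at }\xi.$$

So the asserted inequality holds almost everywhere.

Now mollify $u$ in a coordinate chart. The first and second derivatives converge almost everywhere, the gradients stay bounded, and the Hessians stay bounded above. By ellipticity, the corresponding divergences are bounded above. Fatou's lemma then gives the inequality in the sense of distributions. ∎

**Proposition 4.2.** *For a suitable $L=L(n)$, the compact set $T:=\{\xi\in\mathbb S:e^{u_0(\xi)}\xi\notin\Omega\}$ satisfies*

$$|\mathbb S\setminus T|\le C\varepsilon^q,\qquad q:=\frac{n-1}{n-2}.$$

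*Proof.* Let $u=u_\eta$ with $\eta>0$. The distribution $\nu:=\operatorname{div}(\nabla u/\omega)$ has integral zero. By Lemma 4.1 it is a measure of total variation at most $C\varepsilon$. We write

$$\nabla u=\nabla\Delta^{-1}\nu+\nabla\Delta^{-1}\operatorname{div}\big((1-\omega^{-1})\nabla u\big).$$

The gradient of the Green function of $\mathbb S$ is bounded by $C\vartheta^{2-n}$. So the first term has norm at most $C\varepsilon$ in weak $L^q$. The operator $\nabla\Delta^{-1}\operatorname{div}$ is bounded on $L^p$ for $1<p<\infty$, by the Calderón–Zygmund theorem, and hence on weak $L^q$ by interpolation. Since $0\le1-\omega^{-1}\le L^2$,

$$\|\nabla u\|_{q,\infty}\le C\varepsilon+CL^2\|\nabla u\|_{q,\infty}.$$

We fix $L$ so that $CL^2\le1/2$. It follows that

$$|\{|\nabla u_\eta|>L/2\}|\le C\varepsilon^q\quad\text{for all }\eta>0. \tag{4.3}$$

If $\xi\notin T$, no minimizer $y$ for $u_0(\xi)$ has $\hat y=\xi$. By compactness, the minimizers $y_\eta$ for $u_\eta(\xi)$ satisfy $\liminf_{\eta\to0}\vartheta(\xi,\hat y_\eta)>0$. Moving from $\xi$ towards $\hat y_\eta$ decreases $u_\eta$ at a rate at least $L-o(1)$.

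Take a sequence $\eta\downarrow0$. For almost every $\xi\notin T$, all the functions $u_\eta$ of the sequence are differentiable at $\xi$, and eventually $|\nabla u_\eta(\xi)|>L/2$. The result follows from (4.3) and Fatou's lemma. ∎

By (4.1), the set $\{x\neq0:|x|<e^{u_0(\hat x)}\}$ is contained in $\Omega$. For $\xi\in T$, the point $y=e^{u_0(\xi)}\xi$ therefore lies on $\partial\Omega$. Since $u_0$ is Lipschitz, $\Omega$ contains a small open cone with vertex $y$ and axis $-\xi$. So the ray through $y$ leaves $\Omega$ transversally at $y$. By compactness there is $t_0\in(0,\delta(\varepsilon))$ such that

$$e^{u_0(\xi)+t}\xi\notin\overline\Omega\qquad\text{for all }\xi\in T,\ 0<t<t_0.$$

Choose a smooth function $w$ on $\mathbb S$ with $u_0<w<u_0+t_0$ and $|\nabla w|\le2$, and put

$$B':=\{t\xi:\ \xi\in\mathbb S,\ 0\le t\le e^{w(\xi)}\}.$$

The inclusions in (1.2) follow from (4.2). The set $\partial B'\cap\overline\Omega$ lies over $\mathbb S\setminus T$, so its area is at most $C\varepsilon^q$. This proves (1.2).

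## 4.2 Optimality

**Example 4.3** (**Unduloid**). Let $r=1-\varepsilon$ with $\varepsilon$ small, and put $\lambda:=r^{n-2}\varepsilon$. Let $a$ be the smaller root in $(0,1)$ of $a^{n-2}(1-a)=\lambda$, so that $a\sim\varepsilon^{1/(n-2)}$. The Delaunay domain $\Omega=\{|x'|<f(x_n)\}$ has $H=n-1$ (see [HY]). Here $f$ is even and periodic, oscillates between $f(0)=r$ and $a$, and satisfies

$$(1+f'^2)^{-1/2}=f+\lambda f^{2-n}.$$

Put $\Theta(t):=t/\sqrt{1-t^2}$. The first positive height at which $f$ takes the value $b\in[a,r]$ is

$$z(b)=\int_b^r\Theta(f+\lambda f^{2-n})\,\mathrm df.$$

For $f\le r$ we have $f+\lambda f^{2-n}\ge f/r$. Since $\Theta'\ge1$,

$$z(b)\ge\sqrt{r^2-b^2}+\int_b^r\Big(\lambda f^{2-n}-\frac{\varepsilon f}{r}\Big)\mathrm df, \tag{4.4}$$

and the integrand is nonnegative. In particular, $\Omega$ contains $B_r$. It also contains the cylinder $\{|x'|<a\}$.

Let $B'\supset B_r$ be any compact domain. Its boundary meets every vertical line in this cylinder, so

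$$\mathcal H^{n-1}(\partial B'\cap\Omega)\ge ca^{n-1}\ge c\varepsilon^q.$$

Next, fix $K>1$. By (4.4), $z(Ka)\ge1+c_K\delta(\varepsilon)$ for small $\varepsilon$, with $c_K>0$. If $B'\subset B_{1+o(\delta(\varepsilon))}$, then every vertical line with $|x'|<Ka$ meets $\partial B'$ inside $\Omega$. Thus $\mathcal H^{n-1}(\partial B'\cap\Omega)\ge cK^{n-1}\varepsilon^q$ for small $\varepsilon$. As $K$ is arbitrary, the area bound in (1.2) fails.

The proof of Theorem A is complete. ∎

# 5 From mean convex boundaries to the Abresch–Gromoll inequality

We now replace $d$ by the distance from a second point. The layers can be very wide, so they have to be cut off laterally.

## 5.1 Proof of (1.5)

We scale so that $h=1$ and put $\varepsilon:=1/\ell$. Since $v(x)\le2$, we may assume $\varepsilon$ small. In this subsection we write

$$B_R:=B(x,R),\quad V:=|B_1|,\quad \rho_i:=\operatorname{dist}(p_i,\cdot),\quad \tau:=\rho_1-\rho_2,\quad w:=v+\varepsilon,$$

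and we set $\theta:=1/(2n)$ and $R_0:=2n+4$. Almost everywhere,

$$\nabla\tau\cdot\nabla w=0,\qquad \nabla\rho_1\cdot\nabla w=\tfrac12|\nabla w|^2,\qquad \nabla\rho_1\cdot\nabla\tau=2-\tfrac12|\nabla w|^2. \tag{5.1}$$

In $B_{10R_0}$ we have $\Delta\rho_i\le C\varepsilon$, and hence $\Delta w\le C\varepsilon\le Cw$, in the sense of distributions.

For such a positive supersolution, the weak Harnack inequality bounds the $L^p$ mean on $B_{R_0}$ by a constant times the infimum, for every $p<n/(n-2)$. This is [GT]-Theorem 8.18, whose proof applies here by the Sobolev and Poincaré inequalities of [SC]-Chapter 5. The infimum of $w$ is $\varepsilon$. Using also (1.4) at the points of $B_{R_0}$, we get

$$\int_{B_{R_0}}w^{1+\theta}\le C\varepsilon^{1+\theta}V,\qquad \sup_{B_{R_0}}w\le C\varepsilon^{2\theta}. \tag{5.2}$$

**Lemma 5.1.** *For $\varepsilon\le t\le1$ and all $\alpha<\beta$,*

$$\int_{B_{2t}\cap\{\alpha<v<\beta\}}|\nabla v|^2\le C\varepsilon tV(\beta-\alpha).$$

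*Proof.* Let $\chi=\chi(\tau)$ be a Lipschitz function with values in $[0,1]$, equal to $1$ for $|\tau-\tau(x)|\le4t$ and to $0$ for $|\tau-\tau(x)|\ge5t$. Then $\chi=1$ on $B_{2t}$. Let $\eta_R$ be a $1$-Lipschitz cutoff, equal to $1$ on $B_R$ and to $0$ outside $B_{R+1}$. Set

$$I(R):=\int_{B_R}\chi\,w^{1+\theta}.$$

We test $\Delta w\le Cw$ with $\chi\eta_R^2w^{-\theta}$. By (5.1) no derivative of $\chi$ appears. Young's inequality and $w\ge\varepsilon$ give, for $R\le R_0-1$,

$$\int_{B_R}\chi\,w^{-1-\theta}|\nabla w|^2\le C\int_{B_{R+1}}\chi\,w^{1-\theta}\le C\varepsilon^{-2\theta}I(R+1). \tag{5.3}$$

The same holds with $\chi$ replaced by $1$. Combining these two inequalities with (5.2), we find

$$\int_{B_{R_0-1}}w^\theta|\nabla w|^2\le C\varepsilon^{1+\theta}V,\qquad \int_{B_R}\chi\,w^{1+\theta}|\nabla w|^2\le C\varepsilon^{1/n}I(R+1). \tag{5.4}$$

Next let $\Xi(a):=\int_a^\infty\chi$, so that $0\le\Xi\le10t$. We test $\Delta\rho_1\le C$ with $\Xi(\tau)\eta_Rw^{1+\theta}$. By (5.1),

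$$\int\chi\,\eta_R\,w^{1+\theta}\big(2-\tfrac12|\nabla w|^2\big)\le Ct\int_{B_{R+1}}\big(w^{1+\theta}+w^\theta|\nabla w|^2\big).$$

With (5.2) and (5.4) this yields

$$I(R)\le C\varepsilon^{1/n}I(R+2)+Ct\varepsilon^{1+\theta}V,\qquad R\le R_0-2.$$

Apply this $n$ times, starting from $R=4$, and use (5.2) and $\varepsilon\le t$. We obtain $I(4)\le Ct\varepsilon^{1+\theta}V$. By (5.3), the Cauchy–Schwarz inequality and $w\ge\varepsilon$,

$$\int_{B_3}\chi\,\big(|\nabla w|+\varepsilon\big)\le C\varepsilon^{-\theta}I(4)\le C\varepsilon tV. \tag{5.5}$$

Finally, test $\Delta v\le C\varepsilon$ with $\chi\eta_2\psi(v)$, where $\psi$ decreases linearly from $1$ to $0$ on $[\alpha,\beta]$. This bounds $\int\chi\eta_2|\psi'(v)||\nabla v|^2$ by a constant times the left side of (5.5). ∎

Let $m(t)$ be a median of $v$ on $B_t$. By Bishop–Gromov, $|B_t|\ge t^nV$ for $t\le1$. Lemmas 5.1 and 2.4 therefore give

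$$|m(t)-m(t/2)|\le C\varepsilon t^{3-n},\qquad \varepsilon\le t\le1.$$

Moreover $m(1)\le C\varepsilon$ by (5.2), and $v(x)\le m(t)+2t$ for every $t$. Summing over the dyadic numbers $t\in[\varepsilon^{1/(n-2)},1]$, we conclude that $v(x)\le C\delta(\varepsilon)$. This is (1.5). ∎

## 5.2 Optimality

We perturb the product of a line with an asymptotically conical manifold by a term that decays like a Newtonian potential. Metrics of positive Ricci curvature that split only at infinity were constructed in [KW]. Unlike those, our perturbation also decays in the direction of the line.

**Example 5.2.** *The product metric.* For small $\beta\in(0,1/2)$, let $\Sigma$ be $\mathbb R^{n-1}$ with the metric $g_\Sigma=\mathrm dz^2+f(z)^2g_{\mathbb S^{n-2}}$, where

$$f(0)=0,\qquad f'(z)=1-\beta+\beta(1+z^2)^{-1/4}.$$

Since $0<f'\le1$, we have

$$\operatorname{Ric}_\Sigma\ge-f''/f\ge\tfrac\beta2(1+z^2)^{-5/4}.$$

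The function $Q:=\frac2{1-\beta}\int_0^zf$ satisfies

$$z^2\le Q\le2z^2,\qquad \nabla^2Q=\frac{2f'}{1-\beta}\,g_\Sigma,\qquad |\nabla Q|\le2z+8\beta\sqrt z.$$

On $\mathbb R\times\Sigma$, with the metric $g_0=\mathrm dt^2+g_\Sigma$, put $S=R^2:=1+t^2+Q$. Then

$$\Delta S\ge2n,\qquad |\nabla^2S|\le C,\qquad |\nabla S|^2\le4S(1+C\beta S^{-1/4}),$$

with $C$ independent of $\beta$. Define

$$\Psi(S):=\int_S^\infty a^{-n/2}(2-a^{-1/4})\,\mathrm da.$$

We have $\Psi'<0$, $0<\Psi''\le nS^{-n/2-1}$, and $2n\Psi'+4S\Psi''=-S^{-n/2-1/4}$. So we can fix $\beta$ small enough that $\Phi:=\Psi(S)$ satisfies

$$-\Delta\Phi\ge\tfrac12R^{-n-1/2},\qquad 0<\Phi\le CR^{2-n},\qquad |\nabla\Phi|\le CR^{1-n},\qquad |\nabla^2\Phi|\le CR^{-n}.$$

*The perturbation.* For small $\lambda>0$, let $\phi:=\lambda\Phi$ and

$$g:=e^{2\phi}\mathrm dt^2+e^{2\phi/(n-1)}g_\Sigma.$$

This metric is complete, since $g_0\le g\le e^{2\phi}g_0$. The tensors $\mathrm dt^2$ and $g_\Sigma$ are parallel for $g_0$. Hence

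$$\operatorname{Ric}_g=\operatorname{Ric}_{g_0}+\mathcal L+O\big(\phi|\nabla^2\phi|+|\nabla\phi|^2\big),$$

where $\mathcal L=O(|\nabla^2\phi|)$ is the linearized Ricci tensor in the direction $\dot g=2\phi\,(\mathrm dt^2+g_\Sigma/(n-1))$. As $\operatorname{tr}\dot g=4\phi$,

$$\mathcal L_{tt}=\nabla^i\nabla_t\dot g_{it}-\tfrac12\Delta\dot g_{tt}-\tfrac12\partial_t^2\operatorname{tr}\dot g=-\Delta\phi.$$

For $X$ tangent to $\Sigma$, the value of $\operatorname{Ric}_g$ on $a\partial_t+X$ is therefore at least

$$\big(\tfrac\lambda2R^{-n-1/2}-C\lambda^2R^{2-2n}\big)a^2-C\lambda R^{-n}|a||X|+\big(cR^{-5/2}-C\lambda R^{-n}\big)|X|^2.$$

Since $n\ge3$ and $R\ge1$, this form is positive definite when $\lambda$ is small. We fix such a $\lambda$. From now on constants may depend on $g$.

*The triangles.* Let $o$ be the pole of $\Sigma$. Take $x=(0,o)$, $p_1=(T,o)$ and $p_2=(-T,o)$, with $T\to\infty$. Then $T\le\ell\le CT$.

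Let $T+D(z)$ be the distance from $p_1$ to a point of $\{t=0\}$ with radial coordinate $z$. By the symmetry $t\mapsto-t$, a minimizing geodesic from $p_1$ to $p_2$ crosses $\{t=0\}$ at a minimum point $z_*$ of $D$. Thus

$$v(x)=2\big(D(0)-D(z_*)\big),\qquad h\le Cz_*.$$

Since $g\ge g_0$, we also have

$$D(z)\ge\sqrt{T^2+z^2}-T. \tag{5.6}$$

*The case $n\ge4$.* Using the $g_0$-geodesic as a competitor, we get

$$D(z)\le z^2/T+Cz^{3-n},\qquad 1\le z\le T.$$

The choice $z=T^{1/(n-1)}$ gives $D(z_*)\le CT^{(3-n)/(n-1)}\to0$. Then (5.6) gives $z_*\le CT^{1/(n-1)}$.

On the other hand $D(0)\ge c$, because $g\ge(1+c)g_0$ on the unit $g_0$-ball about $x$. Hence $v(x)\ge c$ for large $T$, while $h/\ell\to0$ and

$$h\,\delta(h/\ell)=(h^{n-1}/\ell)^{1/(n-2)}\le C.$$

*The case $n=3$.* Now $\phi=4\lambda/R+O(R^{-3/2})$. Along the $g_0$-geodesic joining $p_1$ to a point with $t=0$ and $z=\sqrt T$, we have $R\ge\max\{t,\sqrt T/2\}$. So

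$$D(z_*)\le D(\sqrt T)\le2\lambda\log T+C. \tag{5.7}$$

In particular $z_*\le T$, by (5.6).

For a lower bound, let $\rho_0$ be the $g_0$-distance from $p_1$, and put $b:=4\lambda\log R-\rho_0$. Using $|\nabla R|\le1+CR^{-1/2}$ and $z/\rho_0\le\min\{1,2R/T\}$, we find

$$|\mathrm db|_{g_0}^2\le1+8\lambda/R+CR^{-3/2},\qquad (\partial_tb)^2\ge1-2R/T-C/R.$$

Consequently,

$$|\mathrm db|_g^2\le|\mathrm db|_{g_0}^2-(1-e^{-2\phi})(\partial_tb)^2\le1+CR^{-3/2}+C/T.$$

We integrate $\mathrm db$ along a minimizing geodesic to $p_1$ from a point with $t=0$ and $z\le T$. Its length is at most $CT$. Its part in $\{R\le2^i\}$ has length at most the diameter of that set, which is at most $C2^i$. The error terms thus have bounded integrals, and

$$D(z)\ge\sqrt{T^2+z^2}-T+4\lambda\log\frac T{1+z}-C,\qquad 0\le z\le T. \tag{5.8}$$

Comparing (5.7) with (5.8) at $z=z_*$ gives $z_*\le C\sqrt T$. Comparing it with (5.8) at $z=0$ gives $v(x)\ge4\lambda\log T-C$. On the other hand $h/\ell\to0$, and

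$$h\,\delta(h/\ell)=\frac{h^2}{\ell}\log\frac\ell h\le C\log T.$$

In both cases $v(x)\ge c\,h\,\delta(h/\ell)$ along a family with $h/\ell\to0$. This completes the proof of Theorem C. ∎
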